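# Hodge theory and formality for arbitrary intersections of complex Lagrangians

Claude

*Autonomous unpublished manuscript*

**Abstract.** D'Agnolo and Schapira attach a deformation quantization module to each Lagrangian submanifold, twisted by half-forms, of a holomorphic symplectic manifold. We prove that the dg category of these modules on compact Kähler Lagrangians is formal, and that it is the trivial deformation of the corresponding dg category of coherent sheaves. No condition is imposed on the intersections. We also prove Hodge-to-de Rham degeneration, hard Lefschetz and the weight–monodromy property for any compact intersection of Kähler Lagrangians.

## 1. Introduction

Let $X$ be a holomorphic symplectic manifold of dimension $2n$, and put $k=\mathbb C((\hbar))$. Let $\mathcal A$ be the canonical deformation quantization algebroid of $X$ over $\mathbb C[[\hbar]]$ [K2, PS], and let $\mathcal W=\mathcal A[\hbar^{-1}]$.

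A *brane* $a$ is a closed connected Lagrangian submanifold $L_a$ with a vector bundle $\mathcal F_a$ glued from sums of local square roots of $K_{L_a}$ by constant unitary matrices. It is *orthogonal* if the matrices are real. The basic example is a square root of $K_{L_a}$. The construction of D'Agnolo and Schapira [DS] gives a canonical $\mathcal A$-module $\mathcal M_a$ with $\mathcal M_a/\hbar\mathcal M_a=\mathcal F_a$. Put $M_a=\mathcal M_a[\hbar^{-1}]$.

**Theorem A.** Let $a,b$ be branes. Assume that $Z=L_a\cap L_b$ is compact and has a neighbourhood in $L_a$ with a Kähler class $\omega$.

1. Each $\operatorname{Ext}^i_{\mathcal A}(\mathcal M_a,\mathcal M_b)$ is a free $\mathbb C[[\hbar]]$-module of finite rank. Hence
$$\dim_{\mathbb C}\operatorname{Ext}^i_{\mathcal O_X}(\mathcal F_a,\mathcal F_b)=\dim_k\operatorname{Ext}^i_{\mathcal W}(M_a,M_b).$$
2. For $j\ge0$, the map $\omega^j:\operatorname{Ext}^{n-j}_{\mathcal W}(M_a,M_b)\to\operatorname{Ext}^{n+j}_{\mathcal W}(M_a,M_b)$ is an isomorphism.
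3. If $a,b$ are orthogonal, then $\operatorname{Ext}^i_{\mathcal A}(\mathcal M_a,\mathcal M_b)$ is a Hodge lattice of weight $i$ (Definition 3.1). That is, it defines a mixed Hodge structure whose weight filtration is the monodromy filtration centred at $i$.

For square roots of canonical bundles, Gunningham and Safronov [GS] identify $\operatorname{Ext}^i_{\mathcal W}(M_a,M_b)$ with $H^{i-n}(Z,\phi_Z)\otimes k$, where $\phi_Z$ is the Donaldson–Thomas perverse sheaf of [BBDJS]. Thus $H^*(Z,\phi_Z)$ satisfies hard Lefschetz, and
$$\dim\operatorname{Ext}^i_{\mathcal O_X}(K_{L_a}^{1/2},K_{L_b}^{1/2})=\dim H^{i-n}(Z,\phi_Z),$$
however singular or nonreduced $Z$ is.

**Theorem B.** Take any set of branes whose supports are compact Kähler manifolds. Let $\mathsf E$ be the dg category with morphism complexes $\operatorname{RHom}_{\mathcal A}(\mathcal M_a,\mathcal M_b)$. Let $\mathsf H$ be the graded category with morphism spaces $\operatorname{Ext}^*_{\mathcal O_X}(\mathcal F_a,\mathcal F_b)$ and zero differential. There is a $\mathbb C[[\hbar]]$-linear quasi-equivalence, the identity on objects,
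$$\mathsf E\simeq\mathsf H\otimes_{\mathbb C}\mathbb C[[\hbar]].$$
In particular, the dg category of the sheaves $\mathcal F_a$ and the dg category of the $\mathcal W$-modules $M_a$ are both formal, and the second is obtained from the first by extending scalars to $k$.

The second category is the deformation quantization model of the holomorphic Fukaya category [GS]. The Kähler hypothesis is needed: both theorems fail for the zero section in the cotangent bundle of the Iwasawa manifold.

### Previous results

For the zero section of a cotangent bundle, these theorems reduce to classical Hodge theory and the formality theorem of [DGMS].

Mladenov proved degeneration and formality for one compact Kähler Lagrangian [Ml1], and formality for collections with pairwise *clean* intersections [Ml2]. The latter is the quantization analogue of a conjecture of Smith on Fukaya categories [SV]. Beyond the clean case, [Ml2] conjectures formality under the assumption that the Ext groups are pure. Purity already fails at an isolated intersection point with non-semisimple monodromy. Theorem B assumes neither cleanness nor purity. We make no claim about comparison with Floer theory.

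For the zero section and the graph of $df$ in a cotangent bundle, Theorem A(1) is the Barannikov–Kontsevich theorem [Sab], which Mochizuki extended to Kähler manifolds [Mo2]. Theorem A requires neither a cotangent bundle nor a global potential. Mixed Hodge modules on $\phi_Z$ are constructed in [BBDJS, KL], and Kiem and Li obtain hard Lefschetz by passing to the associated graded for the weight filtration.

### Method

Theorem A rests on an intrinsic Kashiwara–Malgrange filtration of $M_b$ along $L_a$. This globalizes the use of vanishing cycles in [Sab].

For Theorem B, the difficulty is to make the Hodge structures compatible with all higher products. We construct a microlocal version of Kashiwara's conjugation functor [K1] and identify its action by a Hankel contour integral. The obstructions to formality [Kal, Lu] then become Hodge classes of negative weight. The principle that weight–monodromy can replace purity in proving formality appears, for rigid-analytic spaces, in [PZ].

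Every brane is a direct summand of an orthogonal one, obtained by adding the brane with conjugate matrices. Statements A(1) and A(2) pass to summands. Until the end of §6 we therefore work with finitely many orthogonal branes. In local formulas we omit the constant factors $\mathbb C^{\operatorname{rk}\mathcal F_a}$. De Rham complexes start in degree $0$.

## 2. The canonical quantization

In Darboux coordinates $(x,\xi)$, with $x\in U\subset\mathbb C^n$, the algebra $\mathcal A$ is $\mathcal O[[\hbar]]$ with the Moyal product. We write $\partial_j=\xi_j/\hbar$. Let $\mathcal R=\mathcal W\langle\theta\rangle$ be the extension defined by
$$[\theta,P]=(\hbar\partial_\hbar+\xi\cdot\partial_\xi)P.$$
It has the anti-involution $P^*(x,\xi,\hbar)=P(x,\xi,-\hbar)$, $\theta^*=-\theta$.

For a holomorphic function $f$ on $U$, put
$$\mathcal M_f=\mathcal O_U[[\hbar]]\,e^{f/\hbar},\qquad M_f=\mathcal M_f[\hbar^{-1}].$$
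Then $M_f$ is an $\mathcal R$-module on the graph of $df$, with $\theta$ acting as $\hbar\partial_\hbar$. It is resolved by the Koszul complex of the commuting operators
$$\partial_j-(\partial_jf)/\hbar\quad(1\le j\le n),\qquad\theta+f/\hbar.\tag{2.1}$$

A neighbourhood of $\bigcup L_a$ has a contactification to which this union lifts homeomorphically as a Legendrian [DK, Prop. 2.5.3]. Call a chart $(x,\xi,t)$ *good* if each $L_a$ meeting it has a lift of the form $\xi=df_a$, $t=f_a$. Good charts cover $\bigcup L_a$, and $f_a=f_b$ on $L_a\cap L_b$.

Under $\hbar^{-1}=-\partial_t$ and $\theta=\partial_tt$, the ring $\mathcal R$ consists of formal microdifferential operators. We use the constructions of [K2, PS] and [DS, §§5, 6, 9] in the following form.

**(Q1)** A change of charts is locally quantized by a $k$-linear isomorphism $\Phi$ of $\mathcal R$ that preserves $\mathcal A$ and commutes with $*$. It satisfies $\Phi(\theta)=\theta+G/\hbar$, where $G\in\mathcal A$ is even in $\hbar$ and $G\bmod\hbar$ is, up to sign, the difference of the two $t$-coordinates. Two such quantizations differ by $\operatorname{Ad}Q$ for a unique $Q\in1+\hbar\mathcal A$ with $QQ^*=1$. These data define the algebroids $\mathcal A\subset\mathcal W\subset\mathcal R$.

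**(Q2)** Between good charts there is a $\Phi$-semilinear isomorphism $U_a:M_{f_a}\to M_{f'_a}$, unique up to a constant. It preserves lattices. We normalize it, up to sign, by requiring that modulo $\hbar$ it preserve the half-form $u\sqrt{dx}$ on $L_a$ attached to $ue^{f_a/\hbar}$. The module $\mathcal M_a$ is glued by these maps and the constant matrices of $\mathcal F_a$.

Since $\theta$ is well defined modulo $\mathcal W$, it acts as a connection on $R\mathcal Hom_{\mathcal W}(M_a,M_b)$.

**Lemma 2.1.** Let $S\ni0$ be a simply connected domain in $\mathbb C$. Let $\chi_s$, $s\in S$, be a holomorphic family of germs of symplectic transformations with $\chi_0=\mathrm{id}$ and Hamiltonians $H_s$. Suppose the $\chi_s(L_a)$ are graphs. Then the equations
$$\partial_s\Phi_s(P)=[H_s/\hbar,\Phi_s(P)],\qquad\partial_sU_s=(H_s/\hbar)U_s,\qquad\partial_sf_{a,s}=H_s(x,\partial_xf_{a,s}),\tag{2.2}$$
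with $\Phi_0=\mathrm{id}$, $U_0=\mathrm{id}$ and $f_{a,0}=f_a$, define maps as in (Q1) and (Q2). Locally, every transition between good charts is $\Phi=\operatorname{Ad}(Q)\Phi_1$, $U_a=\pm QU_1$ for such a family.

*Proof.* The third equation is the Hamilton–Jacobi equation. Order by order in $\hbar$, the first two are linear transport equations along the flow, so they have unique solutions. Since $(H_s/\hbar)^*=-H_s/\hbar$, the map $\Phi_s$ commutes with $*$. Since $H_s$ has zero subprincipal symbol, the leading equation for $U_s$ is transport of half-forms.

Now let $\chi$ be a change of coordinates. If $\chi(0)=0$, choose a polynomial path $g(s)$ in $\operatorname{Sp}_{2n}(\mathbb C)$ from $1$ to $d\chi(0)$, and put $\chi_s(z)=g(s)g(1)^{-1}\chi(sz)/s$. In general, add a translation linear in $s$.

At the base point, the graph condition fails only for a discrete set of $s$, which contains neither $0$ nor $1$. Choose $S\ni0,1$ relatively compact in its complement. Add a constant to $H_s$ to match the $t$-coordinates, and apply the uniqueness in (Q1) and (Q2). ∎

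## 3. Hodge lattices

Put $\tilde k=\bigcup_m\mathbb C((\hbar^{1/m}))[\ell]$, where $\ell=\log\hbar$. Let $\Lambda$ be a finite free $\mathbb C[[\hbar]]$-module such that $\Lambda[\hbar^{-1}]$ has a regular connection $\theta$ with rational exponents. We do not assume that $\theta$ preserves $\Lambda$.

Let $V$ be the canonical decreasing filtration of $\Lambda[\hbar^{-1}]$ by lattices. It satisfies $\hbar V^\alpha=V^{\alpha+1}$, and $N=\theta-\alpha$ is nilpotent on $\operatorname{gr}_V^\alpha$.

The space $\Lambda^B=\ker(\theta\mid\Lambda\otimes\tilde k)$ carries a monodromy operator. For $p\in\mathbb Q$, let $\Lambda^{[p]}$ be its generalized eigenspace for $e^{2\pi ip}$. Its elements are $\hbar^pe^{-N\ell}e$, where $e$ is a generalized eigenvector of $\theta$ with eigenvalue $-p$. Thus $\Lambda^{[p]}\cong\operatorname{gr}_V^{-p}\Lambda[\hbar^{-1}]$. Let $F^p\subset\Lambda^{[p]}$ correspond to $\operatorname{gr}_V^{-p}\Lambda$. Then $F^{p+1}\subset F^p$.

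**Definition 3.1.** A *Hodge lattice of weight $w$* is such a $\Lambda$ with a monodromy-invariant real structure on $\Lambda^B$, such that
$$\operatorname{gr}^W_m\Lambda^{[p]}=F^p\oplus\overline{F^{m+1-p}}\qquad(m\in\mathbb Z,\ p\in\mathbb Q).$$
Here $W$ is the monodromy filtration of $N$ centred at $w$. Morphisms are horizontal real maps of lattices.

After shifting indices, each $\Lambda^{[p]}$ is a complex mixed Hodge structure.

**Lemma 3.2.** Tensor products and duals of Hodge lattices are Hodge lattices, with weights added and negated respectively. The kernel and cokernel of a morphism of Hodge lattices of weight $w$ are Hodge lattices of weight $w$. In particular, the cokernel is torsion-free.

*Proof.* The graded $\mathbb C[\hbar]$-module $\operatorname{gr}_V\Lambda$ is finite and free. Lift a homogeneous basis to elements $e_j\in\Lambda\cap V^{\alpha_j}$. By completeness these form a basis of $\Lambda$, and
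$$V^\alpha=\bigoplus_j\hbar^{\lceil\alpha-\alpha_j\rceil}\mathbb C[[\hbar]]e_j.$$
Hence $F$ is compatible with tensor products and duals. So is the monodromy filtration, which proves the first assertion.

Let $u:\Lambda\to\Lambda'$ be a morphism of rank $r$. The map $u^B$ is a morphism of mixed Hodge structures, so it is strict. Since $\operatorname{gr}^W$ is exact, the weight filtration of its cokernel is again the monodromy filtration.

Strictness for $F$ says that $\operatorname{gr}_Vu$ has free cokernel. We may therefore choose a basis of $\Lambda'$ as above with $e_1,\dots,e_r\in u(\Lambda)$. These span a saturated submodule of rank $r$, which must equal $u(\Lambda)$. The remaining $e_j$ show that $\operatorname{coker}u$ is free and that its filtration $F$ is the quotient filtration. Kernels follow by duality. ∎

## 4. Proof of Theorem A

Put $L=L_a$. Call a good chart *adapted* if $f_a=0$. In such a chart put $f=f_b$, so that $Z=\{df=0\}$ and $f|_Z=0$.

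### 4.1. An intrinsic filtration

Let $I\subset\mathcal O_X$ be the ideal of $L$, and let $J\subset\mathcal A$ be its preimage. Put
$$V^0\mathcal W=\sum_{p\ge0}\hbar^{-p}J^p,\qquad V^1\mathcal W=\hbar V^0\mathcal W.$$
In an adapted chart, $V^0\mathcal W$ is generated by $\mathcal A$ and the $\partial_j$. It preserves $\mathcal M_a$. Reducing the action on $\mathcal O_U[[\hbar]]$ modulo $\hbar$ identifies $V^0\mathcal W/V^1\mathcal W$ with the differential operators on half-forms of $L$.

The $t$-coordinates of two adapted charts differ by an element of $I^2$, because their difference and its differential $\pm(\xi\,dx-\xi'dx')$ vanish along $L$. By (Q1), $G\in J^2$. So **$\theta$ is well defined modulo $V^1\mathcal W$.**

Filter $\mathcal W$, $M_a$ and $M=M_b$ by letting $F_p$ be $\hbar^{-p}$ times the respective lattice. Subquotients receive the induced filtration. If $f\equiv0$, put $V^\alpha M=\hbar^{\lceil\alpha\rceil}\mathcal M_b$. The local assertions below are then immediate, with $N=0$.

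Otherwise, $B=\mathcal O_U[\hbar^{-1}]e^{f/\hbar}$ is the $\mathcal D$-module $\mathcal O_U[\partial_t]\delta(t-f)$. Its Kashiwara–Malgrange filtration, indexed discretely by $\mathbb Q$, has the following properties [Sa1, §§3.1, 3.2, 5.4; Sa2].

* $V^\alpha B$ is locally finitely generated over $\mathcal D_U[t,\theta]$, and $F_0B\subset V^{>0}B$.
* On $\operatorname{gr}^\alpha_VB$, the operator $N=\theta-\alpha$ is nilpotent and $F$ is a good filtration over $\mathcal D_U$.
* $t:F_pV^\alpha B\to F_pV^{\alpha+1}B$ is bijective for $\alpha>0$.
* $\partial_t:\operatorname{gr}_V^1B\to\operatorname{gr}_V^0B$ is surjective, and $t:\operatorname{gr}_V^0B\to\operatorname{gr}_V^1B$ is injective.

Following Saito's microlocal filtration [Sa2], set
$$V^\alpha M=V^\alpha B\oplus\hbar\mathcal M_f\quad(\alpha\le1),\qquad V^{\alpha+1}M=\hbar V^\alpha M.$$
These are $\mathcal D_U[\hbar,\theta]$-submodules, and $(\operatorname{gr}_V^\alpha M,F)=(\operatorname{gr}_V^\alpha B,F)$ for $\alpha<1$. The graded pieces are supported on $Z$.

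The $V^\alpha M$ are also stable under $\mathcal A$. Indeed, expand an operator in $\xi$ to order $m$. The polynomial part preserves $V^\alpha M$, and the remainder sends $F_pM$ into $V^{m-p}M$.

**Lemma 4.1.** The filtration $V$ on $M|_Z$ is independent of the adapted chart.

*Proof.* The ring $V^0\mathcal R=V^0\mathcal W\langle\theta\rangle$ is intrinsic. Locally, for some $c$,
$$V^0\mathcal R\cdot\mathcal M_b\subset V^0M\subset\hbar^{-c}V^0\mathcal R\cdot\mathcal M_b.$$
So the filtrations $V,V'$ from two charts are commensurable. Both $\theta-\alpha$ and $\theta-\beta$ are nilpotent on $\operatorname{gr}_V^\alpha\operatorname{gr}_{V'}^\beta M$. This module therefore vanishes for $\alpha\ne\beta$, and $V=V'$. ∎

We obtain global filtered $\mathcal D_L$-modules
$$\mathcal G^\alpha=\mathcal Hom_{\mathcal O_L}(\mathcal F_a,\operatorname{gr}_V^\alpha M),$$
each with a nilpotent endomorphism $N$.

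For a $V^0\mathcal W$-module $\mathcal K$, write $\operatorname{DR}\mathcal K=R\mathcal Hom_{V^0\mathcal W}(\mathcal M_a,\mathcal K)$. If $\mathcal K$ is filtered, let $F_0\operatorname{DR}\mathcal K$ be the degree-zero part of the corresponding derived Hom over the $\mathbb Z$-graded Rees ring. These are global objects.

The Koszul resolution of $\mathcal M_a$ by the $\partial_j$ is strict for $F$: in normally ordered symbols, this is strictness of the ordinary Koszul complex for the $I$-adic filtration. So locally
$$F_0\operatorname{DR}\mathcal K=[F_0\mathcal K\to\Omega_U^1\otimes F_1\mathcal K\to\cdots\to\Omega_U^n\otimes F_n\mathcal K].$$
By adjunction along $V^0\mathcal W\to V^0\mathcal W/V^1\mathcal W$, the complex $\operatorname{DR}\operatorname{gr}_V^\alpha M$ is globally the usual filtered de Rham complex of $\mathcal G^\alpha$.

### 4.2. The polarization

In a chart, $\bigoplus_{0\le\alpha<1}\operatorname{DR}\mathcal G^\alpha[n]$ is the perverse sheaf $\phi_f$ of vanishing cycles. Saito's theory gives it a real structure and a polarizing pairing. The next lemma is in the spirit of [BBDJS, GS].

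**Lemma 4.2.** These real structures and pairings agree on overlaps of adapted charts.

*Proof.* They are natural under coordinate changes on $L$, since the half-form factors cancel in $\mathcal G^\alpha$. So we may assume that the change of charts is the identity on $L$. It then has a generating function $x\cdot\eta+h(x,\eta)$ with $h=O(\eta^2)$.

Replace $h$ by $sh$. This gives a family $\chi_s$ fixing $L$ pointwise, with $H_s\in I^2$. The graph condition for $L_b$ at the base point fails for only finitely many $s$. Apply Lemma 2.1 on a domain $S\ni0,1$ avoiding them, and put $\mathbf f(x,s)=f_{b,s}(x)$.

The maps $U_s$ form an isomorphism $\mathbf U:M_{f\circ\mathrm{pr}}\to M_{\mathbf f}$ along $Z\times S$. It is semilinear for the automorphism given by the $\Phi_s$ and by $\partial_s\mapsto\partial_s-H_s/\hbar$.

This automorphism is the identity modulo $V^1$. Indeed, $\Phi_s$ fixes functions of $x$ modulo $J$, fixes $\xi$ modulo $J^2$ and fixes $\theta$ modulo $V^1$, while $H_s/\hbar\in V^1$. The proof of Lemma 4.1, with $\partial_s$ adjoined to $V^0$, shows that $\mathbf U$ respects $V$. Hence $\operatorname{gr}_V\mathbf U$ is $\mathcal D_{U\times S}$-linear.

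By (2.2), $\partial_s\mathbf f=\sum b_j\partial_j\mathbf f$ with each $b_j$ in the ideal $(\partial_1\mathbf f,\dots,\partial_n\mathbf f)$. The flow of $\partial_s-\sum b_j\partial_j$ gives germs of biholomorphisms $g_s$ of $U$, equal to the identity on $Z$, with $f_{b,s}\circ g_s=f$.

Thus the maps $g_s^*\circ\operatorname{DR}\operatorname{gr}_VU_s$ are the restrictions to slices of one automorphism of $\phi_f\boxtimes\mathbb C_S$. Such an automorphism is constant along $S$, and this one is the identity at $s=0$. So $U_1$ acts on vanishing cycles as $(g_1^*)^{-1}$, which preserves the real structure and the pairing.

Finally, $Q\in1+\hbar\mathcal A$ acts trivially on $\operatorname{gr}_V$. Signs and orthogonal matrices also preserve both structures. ∎

We use the following known theorem.

**Theorem 4.3 (Saito, Mochizuki).** Let $(\mathcal G,F)$ be a filtered holonomic $\mathcal D$-module with compact support on a Kähler manifold of dimension $n$. Suppose it has a real structure, a nilpotent endomorphism $N$ and a pairing that make $\operatorname{gr}^W\mathcal G$ a polarized Hodge–Lefschetz module, where $W$ is the monodromy filtration centred at $w$. Then:

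1. the maps $H^i(F_p\operatorname{DR}\mathcal G)\to H^i(\operatorname{DR}\mathcal G)$ are injective;
2. $H^i(\operatorname{DR}\mathcal G)$ is a mixed Hodge structure for the monodromy filtration centred at $w+i-n$;
3. hard Lefschetz holds about degree $n$.

For $N=0$ this is the direct image theorem for the map to a point; see [Sa1, 5.3.1] in the projective case and [Mo1, §1.2] in the Kähler case. The general case follows by Saito's weight spectral sequence argument [Sa1, 4.2.2 and 5.3.4].

Locally, the hypothesis holds for $\mathcal G^0$ with $w=n$. It also holds for $\bigoplus_{0<\alpha<1}\mathcal G^\alpha$ with $w=n-1$ and $F$ shifted by one. Both facts are part of the statement that $\mathcal O_U$ is a polarized Hodge module [Sa1, 5.4.3]. By Lemma 4.2, the hypothesis holds globally. Multiplication by $\hbar$ extends conclusion (1) to every $\mathcal G^\alpha$.

### 4.3. Degeneration

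**Lemma 4.4.** For $\alpha\gg0$, the map $F_0\operatorname{DR}V^\alpha M\to\operatorname{DR}V^\alpha M$ is a quasi-isomorphism.

*Proof.* Multiplying by powers of $\hbar$, it suffices to show that $\operatorname{gr}^F_p\operatorname{DR}V^\beta B$ is acyclic along $Z$ for $0<\beta\le1$ and $p\gg0$.

This is a complex of coherent $\mathcal O_U$-modules. The operator $t$ acts on it as multiplication by $f$, and is injective with cokernel $\operatorname{gr}^F_p\operatorname{DR}(V^\beta B/V^{\beta+1}B)$. The cokernel is acyclic for large $p$ because $F$ is good. Since $f|_Z=0$, Nakayama's lemma gives the claim. Compactness of $Z$ makes the bound uniform. ∎

Put $G^\alpha=R\Gamma(Z,F_0\operatorname{DR}V^\alpha M)$ and $E^i=\operatorname{Ext}^i_{\mathcal W}(M_a,M_b)$. For $\alpha\le-n$ we have $F_nM\subset V^\alpha M$, so
$$G^\alpha=\operatorname{RHom}_{\mathcal A}(\mathcal M_a,\mathcal M_b).$$
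This has finitely generated cohomology over $\mathbb C[[\hbar]]$ by [KS2, Thm. 3.2.1].

The cone of $G^{>\alpha}\to G^\alpha$ is $R\Gamma(F_0\operatorname{DR}\mathcal G^\alpha)$, which has finite-dimensional cohomology. So every $H^i(G^\alpha)$ is finitely generated and becomes $E^i$ after inverting $\hbar$.

**Claim.** The map $H^i(G^\alpha)\to E^i$ is injective for all $i$ and $\alpha$.

First let $\alpha$ be large. By Lemma 4.4, $\theta$ acts on $H^i(G^\alpha)$, and $\hbar:G^\alpha\to G^{\alpha+1}$ is an isomorphism. The quotient $H^i(G^\alpha)/\hbar$ embeds in $H^i(\operatorname{DR}(V^\alpha/V^{\alpha+1}))$, where the eigenvalues of $\theta$ lie in $[\alpha,\alpha+1)$. Since $\theta\hbar=\hbar(\theta+1)$, Krull's intersection theorem shows that $\theta$ has no eigenvalue less than $\alpha$ on $H^i(G^\alpha)$.

Apply this to $\alpha+1$. It shows that the connecting map
$$H^{i-1}(\operatorname{DR}(V^\alpha/V^{\alpha+1}))\to H^i(G^{\alpha+1})$$
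is zero. Hence $\hbar$ is injective on $H^i(G^\alpha)$, which proves the claim for large $\alpha$.

Now use descending induction on the discrete set of jumps. Let $u\in H^i(G^\alpha)$ map to zero in $E^i$. By induction, $\hbar u=0$ in $H^i(G^{\alpha+1})$. By Theorem 4.3(1), the map
$$\hbar:H^i(F_0\operatorname{DR}\mathcal G^\alpha)\to H^i(F_0\operatorname{DR}\mathcal G^{\alpha+1})\cong H^i(F_1\operatorname{DR}\mathcal G^\alpha)$$
is injective. So $u$ has zero image in $H^i(F_0\operatorname{DR}\mathcal G^\alpha)$ and comes from $H^i(G^{>\alpha})$. By induction again, $u=0$. This proves the claim.

Taking $\alpha\le-n$ shows that $\Lambda=\operatorname{Ext}^i_{\mathcal A}(\mathcal M_a,\mathcal M_b)$ is free. The derived reduction of $\operatorname{RHom}_{\mathcal A}(\mathcal M_a,\mathcal M_b)$ modulo $\hbar$ is $\operatorname{RHom}_{\mathcal O_X}(\mathcal F_a,\mathcal F_b)$, so A(1) follows.

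The lattices $\hbar^{-m}H^i(G^{\alpha+m})$, for $m\gg0$, show that $E^i$ is regular with rational exponents, and they form its canonical $V$-filtration. By the claim and Theorem 4.3(1), we have $H^i(G^\alpha)=\Lambda\cap V^\alpha E^i$ and
$$\operatorname{gr}_V^\alpha E^i=H^i(\operatorname{DR}\mathcal G^\alpha),\qquad\operatorname{gr}_V^\alpha\Lambda=H^i(F_0\operatorname{DR}\mathcal G^\alpha).\tag{4.1}$$
So A(2) follows from Theorem 4.3(3).

For A(3), apply Theorem 4.3(2). On the part $\alpha=0$, the filtration of Definition 3.1 is Saito's, and the weights are centred at $i$. For $0<\alpha<1$, our $F^{-\alpha}$ is Saito's $F^{-1}$. Hodge indices are therefore raised by $1-\alpha$, and by $\alpha$ on the conjugate eigenspace. This moves the centre from $i-1$ to $i$. ∎

## 5. Complex conjugation as a dg functor

Assume now that all $L_a$ are compact Kähler. A tilde denotes $-\otimes_k\tilde k$. Put
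$$P_{ab}=R\mathcal Hom_{\tilde{\mathcal R}}(\tilde M_a,\tilde M_b).$$
Let $\mathsf E^B$ be the $\mathbb C$-linear dg category with morphism complexes $R\Gamma(P_{ab})$.

The complex $\mathsf E^B(a,b)$ is the fibre of $\theta$ on $\operatorname{RHom}_{\tilde{\mathcal W}}(\tilde M_a,\tilde M_b)$. By compactness, the latter is $\mathsf E(a,b)\otimes\tilde k$. Regularity gives $H^i\mathsf E^B(a,b)=(H^i\mathsf E(a,b))^B$. So restriction and extension of scalars give a quasi-equivalence
$$\mathsf E^B\otimes_{\mathbb C}\tilde k\simeq\mathsf E\otimes_{\mathbb C[[\hbar]]}\tilde k.\tag{5.1}$$

In an adapted chart, $P=P_{ab}$ is the de Rham complex of $\tilde M_f$ in the variables $(x,\hbar)$. It splits as $\bigoplus_{0<\alpha\le1}P_\alpha$, where
$$P_\alpha=\operatorname{DR}\big[\hbar^{-\alpha}M[\ell]\xrightarrow{\ \theta\ }\hbar^{-\alpha}M[\ell]\,\tfrac{d\hbar}{\hbar}\big].$$

**Lemma 5.1.** The maps $M\leftarrow V^\alpha M\to\operatorname{gr}_V^\alpha M$ induce an isomorphism $P_\alpha\cong\operatorname{DR}\mathcal G^\alpha$ compatible with (4.1). In particular, $P[n]$ is perverse.

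*Proof.* The operator $\theta-\alpha$ is invertible on $M/V^\alpha$, and on $V^\beta/V^\gamma$ for $\gamma>\beta>\alpha$. For large $\beta$, Lemma 4.4 shows that $\operatorname{DR}V^\beta M$ is derived $\hbar$-complete on $U$, since each $F_pV^\beta M$ lies between two $\hbar$-power multiples of $\mathcal M_f$. Hence $\theta-\alpha$ is invertible on $\operatorname{DR}V^\beta M$, and so on $\operatorname{DR}V^{>\alpha}M$.

Filtering by degree in $\ell$, we may now replace $M$ by $\operatorname{gr}_V^\alpha M$ in $P_\alpha$. The differential $\theta$ becomes $N+\partial_\ell$. This is surjective with kernel $\hbar^{-\alpha}e^{-N\ell}\operatorname{gr}_V^\alpha M$. ∎

Let $\sigma_0$ be the real structure on $P$ given by Lemma 4.2.

**Proposition 5.2.** There is an antilinear quasi-autoequivalence $\sigma$ of $\mathsf E^B$ that fixes the objects and acts on cohomology as $g^{-1}\sigma_0g$. Here $g$ acts on each $P_\alpha$ by an invertible power series in $N$.

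Such a $g$ acts by a scalar on each monodromy eigenspace of $\operatorname{gr}^W$. So the Ext modules are also Hodge lattices for the real structure $\sigma$. The proof has five steps.

### Step 1. A sheaf of microfunctions

Call a smooth function $u(x,\hbar)$, defined for small complex $\hbar\neq0$, *moderate* if each derivative is $O(|\hbar|^{-m})$ for some $m$, locally uniformly in $x$. Call it *flat* if each derivative is $O(|\hbar|^\infty)$. By interpolation, a moderate function that is $O(|\hbar|^\infty)$ is flat. Let $\mathcal S$ be the sheaf on $U$ of germs of moderate functions modulo flat ones.

For smooth compactly supported symbols $p$, put
$$\operatorname{Op}(p)u(x)=(\pi|\hbar|)^{-2n}\iint e^{2i\operatorname{Im}((x-y)\cdot\xi/\hbar)}\,p\big(\tfrac{x+y}2,\xi,\hbar\big)\,u(y)\,dy\,d\xi.$$
This is the usual semiclassical Weyl calculus on $\mathbb R^{2n}$ [Zw], with small parameter $|\hbar|$ and compact parameter $\arg\hbar$. Let $\mathcal C$ be the sheaf on $T^*U$ whose stalk at $(x,\xi)$ is $\mathcal S_x$ modulo the functions that are microlocally $O(|\hbar|^\infty)$ near $(x,\xi)$, uniformly in $\arg\hbar$.

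The symbol product is the Moyal product with parameter $\hbar$ in $(x,\xi)$ and parameter $-\bar\hbar$ in $(\bar x,\bar\xi)$. By cutoffs and Borel summation, $\mathcal R$ acts on $\mathcal C$, with $\theta=\hbar\partial_\hbar$.

Write $P^\dagger$ for the $L^2$-adjoint of $P\in\mathcal W$, and put $\theta^\dagger=-\bar\hbar\partial_{\bar\hbar}$. The operators $P^\dagger$ have antiholomorphic symbols and commute with $\mathcal R$. They make $\mathcal C$ an $(\mathcal R,\overline{\mathcal R})$-bimodule.

For $u,v\in M_f$, including their exponential factors, define
$$\delta(u,v)=u(x,\hbar)\,\overline{v(x,-\hbar)}\in\mathcal C.$$
This is moderate, because $e^{f/\hbar-\bar f/\bar\hbar}$ has modulus one. The stationary phase expansion gives
$$P\delta(u,v)=\delta(Pu,v),\qquad P^\dagger\delta(u,v)=\delta(u,P^*v).\tag{5.2}$$
Indeed, these identities are clear for symbols polynomial in $\xi$, and each term of the expansion depends on a finite jet of the symbol. In higher rank, $\delta$ includes the standard inner product.

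### Step 2. Gluing

We show that each transition $\Phi$ between good charts has a local lift $T:\mathcal C\to\mathcal C$ satisfying
$$TP=\Phi(P)T,\qquad TP^\dagger=\Phi(P)^\dagger T,\qquad T\delta(u,v)=\delta(U_au,U_av)\tag{5.3}$$
simultaneously for all $L_a$ through the given point.

Take a family as in Lemma 2.1, and restrict it to a real path from $0$ to $1$ in $S$, absorbing the velocity into $H_s$. Choose a compactly supported cutoff $\rho$ equal to $1$ near the trajectory of the base point. Solve
$$\partial_sT_s=(Y_s-Y_s^\dagger)T_s,\qquad Y_s=\operatorname{Op}(\rho H_s)/\hbar,\qquad T_0=1.$$
The operators $T_s$ are unitary, and Duhamel's formula shows that they preserve moderate functions. They are semiclassical Fourier integral operators and transport microsupports along their Hamiltonian flow [Zw, Chs. 10–11]. Near the trajectory, that flow is $\chi_s$ for every value of $\arg\hbar$.

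By (2.2) and (5.2), the three expressions
$$T_s^{-1}\Phi_s(P)T_s,\qquad T_s^{-1}\Phi_s(P)^\dagger T_s,\qquad T_s^{-1}\delta(U_su,U_sv)$$
have zero $s$-derivative microlocally near the base point. Hence $T=Q(Q^\dagger)^{-1}T_1$ satisfies (5.3). The sign of $U_a$ cancels in $\delta$.

Now consider a composite of such operators, their inverses and operators $Q(Q^\dagger)^{-1}$ that induces the identity on $\mathcal R$. It is a Fourier integral operator over the identity germ, hence a scalar function of $\hbar$ times a pseudodifferential operator. It commutes with $x,\xi,x^\dagger,\xi^\dagger$, so its full symbol is independent of $(x,\xi)$. It fixes $\delta(e^{f_a/\hbar},e^{f_a/\hbar})$, so it is the identity on $\mathcal C$.

This proves both that $T$ is independent of choices and that the cocycle condition holds. So $\mathcal C$ is a global bimodule over the algebroids on $\bigcup L_a$, and $\delta$ is globally defined on each $M_a$.

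### Step 3. A Dolbeault lemma

Let $M_a^*$ be $M_a$, viewed as a right module through $*$. We claim that $\delta$ induces an isomorphism
$$M_a\xrightarrow{\ \sim\ }R\mathcal Hom_{\overline{\mathcal R}^{\rm op}}(\overline{M_a^*},\mathcal C).\tag{5.4}$$

The claim is local. Multiplying by $e^{-f_a/\hbar+\bar f_a/\bar\hbar}$, we may assume $f_a=0$. By (2.1), the right side is then the Dolbeault complex of $\mathcal C$ in $(x,\hbar)$. It is acyclic where $\xi\ne0$, by ellipticity.

At $(x,0)$ we may replace $\mathcal C$ by $\mathcal S_x$. Indeed, the Laplacian $\sum\partial_j\bar\partial_j$ is null-homotopic on the Dolbeault complex. It is also invertible on the kernel of $\mathcal S_x\to\mathcal C_{(x,0)}$, by its Fourier multiplier parametrix away from $\xi=0$.

The Dolbeault complex of moderate functions resolves the functions meromorphic along $\hbar=0$ [KS1, §10]. By Borel's lemma, smooth functions modulo flat ones form $C^\infty_U[[\hbar,\bar\hbar]]$, whose Dolbeault complex resolves $\mathcal O_U[[\hbar]]$. The exact sequence
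$$0\to\text{smooth}/\text{flat}\to\mathcal S\to\text{moderate}/\text{smooth}\to0$$
now shows that the Dolbeault complex of $\mathcal S$ resolves $\mathcal O_U[[\hbar]][\hbar^{-1}]$. This proves (5.4).

### Step 4. The functor

The operators (2.1) are negated by $*$. So locally
$$R\mathcal Hom_{\mathcal R}(M_a,\mathcal R)[n+1]\cong\mathcal Ext^n_{\mathcal W}(M_a,\mathcal W)\cong M_a^*.$$
These isomorphisms are global. By (Q2), the two sets of gluing maps can differ only by constants, which can be read on the lattices modulo $\hbar$. There the isomorphism is the canonical one,
$$\mathcal Ext^n_{\mathcal O_X}(\mathcal F_a,\mathcal O_X)=\mathcal F_a^\vee\otimes K_{L_a}=\mathcal F_a.$$

Powers of $|\hbar|$ and $\log|\hbar|$ act on $\mathcal C$. Hence the conjugate of $\tilde{\mathcal R}$ acts on $\tilde{\mathcal C}$, by $\bar\hbar^\alpha=|\hbar|^{2\alpha}\hbar^{-\alpha}$ and $\bar\ell=\log|\hbar|^2-\ell$. Define an antilinear dg functor on $\tilde{\mathcal R}$-modules by
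$$\kappa(\mathcal K)=\tilde{\mathcal C}\otimes^L_{\overline{\tilde{\mathcal R}}}\overline{\mathcal K}\,[-n-1].$$
Self-duality and (5.4) give $\kappa(\tilde M_a)\cong\tilde M_a$. So $\kappa$ defines $\sigma:\overline{\mathsf E^B}\to\mathsf E^B$.

On Hom sheaves, $\sigma$ is the zigzag
$$\overline P\to R\mathcal Hom(\tilde M_a,\kappa\tilde M_b)\xleftarrow{\ \sim\ }P.\tag{5.5}$$
Compute it in an adapted chart with the resolutions (2.1), and replace $\mathcal C$ by $\mathcal S$ as in Step 3. The middle term becomes the smooth de Rham complex $\mathcal B$ in $(x,\hbar)$ with coefficients in
$$e^{\bar f/\bar\hbar}\tilde{\mathcal S}=e^{f/\hbar}\tilde{\mathcal S}.$$

The right map of (5.5) sends $ue^{f/\hbar}$ to $\delta(ue^{f/\hbar},e^{f/\hbar})\,e^{\bar f/\bar\hbar}$. So it is the inclusion of holomorphic forms. The left map is the action of the de Rham complex on the Koszul complexes by wedge product, applied to $\delta(1,1)=1$. So it is the inclusion of antiholomorphic forms.

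Complex conjugation preserves $\mathcal B$ and exchanges these two inclusions. Therefore $\sigma$ is a quasi-equivalence, and locally it is complex conjugation on $\mathcal B\simeq P$.

### Step 5. Identification of the real structure

Morphisms of perverse sheaves are determined locally. So it suffices to prove $\sigma=g^{-1}\sigma_0g$ in each adapted chart, with $g$ independent of the chart. If $f\equiv0$, then $P$ is the constant sheaf and $\sigma=\sigma_0$. Assume $f\not\equiv0$, and restrict all sheaves to $f^{-1}(0)$.

Let $\mathcal N$ be the de Rham complex of finite sums $\sum f^\beta(\log f)^j\eta_{\beta,j}$, with $\beta\in\mathbb Q$. Here the $\eta_{\beta,j}$ are smooth forms on $\{f\ne0\}$, moderate along $f=0$, taken modulo flat forms. By the Poincaré lemmas with growth conditions [KS1], the moderate complex computes nearby cycles and the flat complex is acyclic along $f=0$. So $\mathcal N$ represents the nearby cycle complex $\psi_f\mathbb C$, with its usual conjugation.

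Let $\gamma$ be the Hankel contour in the $w$-plane, which comes from $-\infty$, follows the unit circle and returns to $-\infty$. Define
$$v:\mathcal B\to\mathcal N[-1]$$
by pulling back along $(x,w)\mapsto(x,\hbar=f(x)/w)$ and integrating over $\gamma$.

The factor $e^{f/\hbar}$ becomes $e^w$, which decays exponentially at both ends of $\gamma$. So the integral converges, preserves moderate growth and flatness, and has no boundary terms. Thus $v$ is a chain map. Being a pullback followed by integration over a real contour, **it commutes with conjugation.**

Let $\Psi_\alpha\subset P_\alpha$ be the subcomplex obtained by replacing $M$ with $V^\alpha B$. Define $\operatorname{ev}:\Psi_\alpha\to\mathcal N[-1]$ to be zero on terms without $d\hbar$, and otherwise by
$$\hbar^{s-m}e^{f/\hbar}\,\eta\wedge\tfrac{d\hbar}{\hbar}\longmapsto s(s-1)\cdots(s-m+1)\,f^{s-m}\eta.$$
Here $\eta$ is a holomorphic form on $U$, and powers of $\ell$ are handled by differentiating in $s$ at $s=-\alpha$.

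Since $\hbar^{-m}e^{f/\hbar}=(-\partial_t)^m\delta(t-f)$, this map is integration against $t^s\,dt$. Together with the projection to $\operatorname{gr}_V^\alpha B$, it gives the Kashiwara–Malgrange isomorphism from $\operatorname{DR}\operatorname{gr}_V^\alpha B$ to the corresponding summand of $\psi_f\mathbb C[-1]$. This is the isomorphism that defines Saito's real structure [Sa1, §3.4].

Hankel's formula
$$\int_\gamma w^{m-s-1}e^w\,dw=\frac{2\pi i}{\Gamma(s-m+1)}=\frac{2\pi i\,s(s-1)\cdots(s-m+1)}{\Gamma(s+1)}$$
shows that $v=\pm2\pi i\,\Gamma(s+1)^{-1}\operatorname{ev}$ on $\Psi_\alpha$. Multiplication by $s$ corresponds to $-\alpha+\partial_\ell$, which acts as $-\alpha-N$ on the kernel in Lemma 5.1. Hence the composite
$$\operatorname{DR}\operatorname{gr}_V^\alpha B\to P_\alpha\xrightarrow{\ v\ }\operatorname{DR}\operatorname{gr}_V^\alpha B$$
equals $\pm2\pi i/\Gamma(1-\alpha-N)$.

If $\alpha<1$, the first arrow is an isomorphism and this power series is invertible.

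If $\alpha=1$, identify $P_1$ with $\operatorname{DR}\operatorname{gr}_V^0B$ by $\hbar^{-1}$. The first arrow becomes the surjection $-\partial_t$. The power series is $N=t\partial_t$ times an invertible series. So $v$ is an invertible series in $N$ times the injection $t$. Up to a constant, $t$ is the variation map, which is real.

Therefore $v=j\circ g$, where $g$ has the stated form and $j$ is a monomorphism of shifted perverse sheaves that is real for $\sigma_0$. Since $v$ is real for $\sigma$, we obtain $\sigma=g^{-1}\sigma_0g$. This proves Proposition 5.2. ∎

## 6. Proof of Theorem B

### 6.1. Formality

By Theorem A, $\mathsf E$ has free cohomology, so it has a minimal $A_\infty$-model. The category $\mathsf E^B$ also has one. Let $C^{r,q}$ be the module of Hochschild cochains of $H^*\mathsf E$ with $r$ inputs and internal degree $q$, and let $d_H$ be the Hochschild differential.

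We recall the obstruction theory [Kal, Lu]. If $m_3=\dots=m_{r-1}=0$ in a minimal model, then $m_r$ defines a class
$$o_r\in O_r:=\operatorname{coker}(d_H:C^{r-1,2-r}\to C^{r,2-r}).$$
If $o_r=0$, an $A_\infty$-isomorphism that is the identity in arities below $r-1$ removes $m_r$.

In characteristic zero, $o_r$ is preserved by every $A_\infty$-isomorphism between two such models. To see this, assume that its linear term is the identity. If its first higher term has arity less than $r-1$, that term is a cocycle. Composing with the exponential of its negative removes it, without changing the operations of arity at most $r$. After finitely many such steps, the two operations $m_r$ differ by a coboundary.

Give the Ext modules the real structure $\sigma$. By (5.1) and Proposition 5.2, composition is horizontal and real, so it is a morphism of Hodge lattices. By Lemma 3.2, $C^{r,q}$ is a Hodge lattice of weight $q$. Hence $O_r$ is a Hodge lattice of weight $2-r$, and in particular it is torsion-free.

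Suppose inductively that $r\ge3$ and that $m_3,\dots,m_{r-1}$ vanish in the models of both $\mathsf E$ and $\mathsf E^B$. Let $o\in O_r$ and $o^B\in O_r^B$ be the two obstruction classes. By (5.1) and invariance, they agree over the fraction field of $\tilde k$.

Thus $o$ is a horizontal element of the lattice $O_r$. This gives $No^B=0$ and $o^B\in F^0$. Invariance under $\sigma$ shows that $o^B$ is real. Since the kernel of $N$ lies in weights at most the centre,
$$o^B\in F^0\cap\overline{F^0}\cap W_{2-r}=0.$$
As $O_r$ is torsion-free, $o=0$ too.

We can therefore remove $m_r$ in both models. The successive isomorphisms stabilize in each arity, so $\mathsf E\simeq H^*\mathsf E$.

### 6.2. Triviality of the deformation

By Lemma 3.2, finite sums of Hodge lattices, graded by weight, form a Tannakian category over $\mathbb R$. Consider the Tannakian subcategory generated by our finitely many Ext modules. It has two fibre functors over $\mathbb C[[\hbar]]$:
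$$\Lambda\mapsto\Lambda,\qquad\Lambda\mapsto\Lambda^B\otimes_{\mathbb C}\mathbb C[[\hbar]].$$
Their tensor isomorphisms form a torsor under an affine algebraic group [DM, Thm. 3.2]. This torsor is smooth and has a point modulo $\hbar$. By Hensel's lemma it has a $\mathbb C[[\hbar]]$-point.

A tensor isomorphism respects the composition maps, because they are morphisms of Hodge lattices. Hence
$$H^*\mathsf E\cong H^*\mathsf E^B\otimes\mathbb C[[\hbar]].$$
Reducing modulo $\hbar$ gives $H^*\mathsf E^B\cong\mathsf H$. This proves Theorem B for finitely many orthogonal branes.

### 6.3. Arbitrary collections

The ring $\mathbb C[[\hbar]]$ is linearly compact. So a system of linear equations over it, each involving finitely many unknowns, is solvable whenever every finite subsystem is.

Take a minimal model for an arbitrary set of orthogonal branes, and suppose $m_3=\dots=m_{r-1}=0$. The equation $m_r=d_H\varphi$ is such a system. It is solvable on each finite set of objects, by §6.1 and the invariance of $o_r$. So it is solvable, and formality follows by induction.

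Next, seek connections $\partial_\hbar+\varphi_{ab}$ on the free modules $H^*\mathsf E(a,b)$, without poles and satisfying the Leibniz rule for composition. This is another such system. It is solvable on finite sets of objects by §6.2, and so it is solvable. The horizontal sections give $H^*\mathsf E\cong\mathsf H\otimes\mathbb C[[\hbar]]$.

Finally, a unitary brane is cut out of an orthogonal brane $a$ by an idempotent in $H^0\mathsf E(a,a)\cong\mathsf H^0(a,a)[[\hbar]]$. Such an idempotent is conjugate to its constant term. So the quasi-equivalence passes to these summands.

Reducing modulo $\hbar$ and inverting $\hbar$ give the last assertions of Theorem B. ∎
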